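\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,enumerate}
\numberwithin{equation}{section}
\newtheorem{lem}{Lemma}[section]
\newtheorem{cor}[lem]{Corollary}
\newtheorem{thm}[lem]{Theorem}
\theoremstyle{remark}
\newtheorem{exam}[lem]{Example}
\newtheorem{prob}[lem]{Problem}
\newcommand\eset{\varnothing}
\newcommand\setm{\setminus}
\newcommand\codim{\operatorname{codim}}
\newcommand\cH{\mathcal{H}}
\newcommand\cS{\mathcal{S}}
\newcommand\cT{\mathcal{T}}
\newcommand\bbF{\mathbb{F}}
\newcommand\bbR{\mathbb{R}}
\newcommand\G{\Gamma}

\begin{document}

\title{Bounded Chromatic Roots}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
If each variable occurs in at most $\Lambda$ of the equations of a hyperplane arrangement, then every complex root of the characteristic polynomial has modulus less than $4\Lambda$, however long the equations are. This proves, with a linear bound, the conjecture of Shrock, Tsai, and Sokal that chromatic roots are bounded in terms of maxmaxflow, as well as its extension to binary matroids. We then determine exactly when chromatic roots are bounded. A class of simple graphs closed under taking subgraphs has bounded chromatic roots if and only if the number of $k$-cycles through an edge is at most exponential in $k$, uniformly over the class. We also treat signed graphs, flows, hypergraphs, and the Potts model.
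\end{abstract}

\maketitle
\tableofcontents

\section{In which we ask how large a chromatic root can be}\label{intro}

We study the complex roots of polynomials that count points lying off an arrangement of hyperplanes. In their theory of inside-out polytopes, Beck and Zaslavsky \cite{BZ} treat a proper coloring of a graph $\G$ as a lattice point of a cube that avoids the hyperplane $x_i=x_j$ for every edge $ij$. The chromatic polynomial $\chi_\G$ is the characteristic polynomial of this arrangement, and colorings of signed graphs and nowhere-zero flows have similar descriptions. The existence of these objects is thus a question about where a polynomial vanishes. We shall see that the geometry is also the right setting for a question usually asked about graphs alone: what keeps the roots bounded?

Some restriction is needed, since chromatic roots are dense in the complex plane \cite{Dense}. Biggs, Damerell, and Sands \cite{BDS} conjectured that it suffices to bound the maximum degree $\Delta$, and Sokal \cite{Sokal} proved that every root has modulus below $7.97\Delta$. The constant was lowered to $6.91$ by Fern\'andez and Procacci \cite{FP}, to $5.94$ by Jenssen, Patel, and Regts \cite{JPR}, and to $4.25$, the best value known to us, by Bencs and Regts \cite{BR}.

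Large degrees alone do not produce large roots, as trees and wheels show. Following a suggestion of Shrock and Tsai \cite{ST}, Sokal conjectured that chromatic roots are bounded in terms of the \emph{maxmaxflow} $\Lambda(\G)$, the greatest number of edge-disjoint paths joining two nodes, and that the bound is linear \cite{Sokal,JS}. He and Jackson extended the conjecture to binary matroids (see \cite{Jackson}), and they bounded the numbers of various subgraphs in terms of maxmaxflow as a step toward a proof \cite{JS}. Royle and Sokal \cite{RS} settled the series-parallel case. For general graphs, as far as we know, no bound in terms of $\Lambda(\G)$ has appeared.

We have two main results. The first, Theorem \ref{T:width}, bounds the roots of any arrangement in which each variable occurs in few equations. It proves both conjectures with the constant $4$ (Corollaries \ref{C:mmf} and \ref{C:matroid}). Since $\Lambda(\G)\le\Delta$, it also improves the bound by the degree. The second, Theorem \ref{T:cycles}, gives a condition that is necessary as well as sufficient: the chromatic roots of a subgraph-closed class are bounded precisely when, for some $c$, every edge lies on at most $c^k$ cycles of length $k$. In particular, Sokal's bound survives, though we lose linearity, if edge-disjoint paths are replaced by internally disjoint ones.

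Both results rest on comparing an arrangement with the arrangement it induces on a subspace. For the first we project along one axis at a time. Projection takes intersections of the hyperplanes to subspaces that have no meaning in the graph, so we carry \emph{all} subspaces through the induction. For the second we use M\"obius inversion in the matroid and then count $2$-connected subgraphs by their ears. (Several ingredients are borrowed. Induction on ratios of partition functions is Dobrushin's method \cite{Dob}, and it is combined with broken circuits in \cite{JPR,BR}. The cancellation in Lemma \ref{L:project} is that of Whitney \cite{Whitney} and Penrose \cite{Penrose}. Equation \eqref{E:MM} is modelled on the Mayer--Montroll equations \cite{MM}. The idea that counting blocks should control the roots is Jackson and Sokal's \cite{JS}.)

A short final section extends the first result to subspace arrangements and complex weights.

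\section{In which we gather our equipment}\label{defs}

Let $\bbF$ be any field. A \emph{subspace} of $\bbF^n$ always means a nonempty affine subspace. An \emph{arrangement} $\cH$ is a finite family of proper subspaces. It is a \emph{hyperplane arrangement} if its members are distinct hyperplanes. Each member $h$ has a complex \emph{weight} $v_h$ with $|1+v_h|\le1$. Outside Lemma \ref{L:project} and Section \ref{subspace}, every weight is $-1$.

For a subspace $s$ and $\cS\subseteq\cH$, put $s_\cS:=s\cap\bigcap\cS$ and $v^\cS:=\prod_{h\in\cS}v_h$. Throughout, $q$ is a nonzero complex number and $z:=1/q$. We define
\[
Z(s,\cH):=\sum_{\cS\subseteq\cH:\ s_\cS\ne\eset} v^\cS z^{\dim s-\dim s_\cS},
\qquad Z(\cH):=Z(\bbF^n,\cH).
\]
When all weights are $-1$, Whitney's expansion says that $q^nZ(\cH)$ is the \emph{characteristic polynomial} $p_\cH(q)$. In that case repeating a member changes nothing, and $Z(s,\cH)=0$ if a member contains $s$.

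A subspace is \emph{parallel} to a vector $b$ if it is invariant under translation by multiples of $b$. The arrangement has \emph{width at most $\Lambda$} if $\bbF^n$ has a basis $b_1,\dots,b_n$ such that
\[
\sum_{h\text{ not parallel to }b_i}|v_h|\le\Lambda\qquad\text{for every }i.
\]
For hyperplanes of weight $-1$ this says that, in suitable coordinates, each variable occurs in at most $\Lambda$ equations.

Graphs are finite and loopless unless we say otherwise. The arrangement $\cH[\G]$ of a graph with $n$ nodes consists of the hyperplanes $x_i=x_j$ in $\bbR^n$ for the edges $ij$, and $\chi_\G=p_{\cH[\G]}$ \cite[Section 5]{BZ}. A \emph{chromatic root} is a complex root of $\chi_\G$.

For matroids we follow \cite{Oxley}. Let $M$ have ground set $E$ and rank function $r$. We write $r_A(U):=r(A\cup U)-r(A)$ and, for disjoint $A,W\subseteq E$,
\[
Z_A(W):=\sum_{U\subseteq W}(-1)^{|U|}z^{r_A(U)},\qquad Z(W):=Z_\eset(W).
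\]
The characteristic polynomial of $M$ is $p_M(q)=q^{r(E)}Z(E)$. A \emph{connected set} of $M$ is a nonempty set on which the restriction of $M$ is connected. In a simple graph these are the single edges and the edge sets of $2$-connected subgraphs. We call them \emph{blocks}, without requiring them to be maximal.

\section{In which we project along an axis}\label{project}

\begin{thm}\label{T:width}
Let $\cH$ be an arrangement of affine hyperplanes, over any field, of width at most $\Lambda$, where $\Lambda\ge1$. Then every complex root of $p_\cH$ has modulus less than $4\Lambda$.
\end{thm}

The proof depends on one identity. Take the basis in the definition of width as the coordinate basis, fix one axis, and let $\pi:\bbF^n\to\bbF^{n-1}$ be the projection along it. Let $\cT$ consist of the members of $\cH$ that are not parallel to the axis. The other members project to an arrangement $\cH'$ in $\bbF^{n-1}$, again of width at most $\Lambda$, which is a hyperplane arrangement if $\cH$ is.

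Order $\cT$ linearly and let $s$ be a subspace. Call $I\subseteq\cT$ \emph{reduced} if $s_I\ne\eset$ and no $h\in I$ contains the intersection of $s$ with the members of $I$ that precede $h$. Let $X_I$ be the set of those $h\in\cT\setm I$ that do contain the intersection of $s$ with the members of $I$ that precede $h$. Put
\[
c_I:=\dim s-\dim s_I,\qquad \theta_I:=\prod_{h\in X_I}(1+v_h).
\]
Then $|\theta_I|\le1$ and $c_I\ge|I|$. For hyperplanes, $c_I=|I|$.

\begin{lem}\label{L:project}
For any weighted arrangement and any subspace $s$,
\begin{equation}\label{E:project}
Z(s,\cH)=\sum_{I\text{ reduced}}\theta_I\,v^I z^{c_I}\,Z(\pi s_I,\cH').
\end{equation}
If $I\neq\eset$, or if $s$ is not parallel to the axis, then $\pi s_I$ has codimension $\codim s+c_I-1$ in $\bbF^{n-1}$.
\end{lem}

\begin{proof}
The members of $\cH\setm\cT$ are unions of fibers of $\pi$, and the fibers of $\pi$ on a subspace $u$ all have the same dimension. Hence $Z(u,\cH\setm\cT)=Z(\pi u,\cH')$. Sorting the subsets of $\cH$ by their intersections with $\cT$, we get
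\[
Z(s,\cH)=\sum_{\cS\subseteq\cT:\ s_\cS\ne\eset}v^\cS z^{\dim s-\dim s_\cS}Z(\pi s_\cS,\cH').
\]
Scan $\cS$ in order, discarding each member that contains the intersection of $s$ with those kept so far. What remains is a reduced set $I$ with $s_I=s_\cS$. The sets that lead to $I$ are exactly the sets $I\cup Y$ with $Y\subseteq X_I$, and their weights sum to $\theta_Iv^I$. This proves \eqref{E:project}. In the cases named, $s_I$ lies in a subspace not parallel to the axis, so $\pi$ is injective on $s_I$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:width}]
Let $|z|\le1/(4\Lambda)$ and $K:=3.2$. We prove by induction on $n$ that $Z(\cH)\ne0$ and that the ratio $R(s):=Z(s,\cH)/Z(\cH)$ satisfies
\begin{align}
|R(s)|&\le K^{\codim s}&&\text{for every subspace }s,\label{E:all}\\
|R(s)-1|&\le\tfrac32&&\text{for every hyperplane }s.\label{E:hyp}
\end{align}
The case $n=0$ is trivial.

Let $n\ge1$ and fix an axis. Let $s$ be $\bbF^n$ or a subspace not parallel to the axis, and put $k:=\codim s$. Every $\theta_I$ is $0$ or $1$, so Lemma \ref{L:project} gives
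\[
N(s):=\frac{Z(s,\cH)}{Z(\cH')}=\sum_{I\subseteq\cT}(-z)^{|I|}w_I(s),
\]
where $w_I(s)$ is either $0$ or the ratio of $\pi s_I$ with respect to $\cH'$. The coefficients have three properties.
\begin{enumerate}[(a)]
\item $|w_I(s)|\le K^{k+|I|-1}$ if $k+|I|\ge1$.
\item $|w_I(s)-1|\le\frac32$ if $k+|I|=2$.
\item $w_I(s)=1$ if $k+|I|\le1$ and $s\notin\cH$.
\end{enumerate}
The first two hold by induction, since the value $0$ satisfies both. In the third, $I$ is reduced, $X_I=\eset$, and $\pi s_I=\bbF^{n-1}$.

Let $m:=|\cT|\le\Lambda$, $a:=m|z|\le\frac14$, and $b:=\binom m2|z|^2\le a^2/2\le\frac1{32}$. Also
\[
\tau:=\sum_{j\ge3}\binom mj(K|z|)^j\le\sum_{j\ge3}\frac{0.8^j}{j!}<0.106 .
\]

First consider $D:=N(\bbF^n)$. By (a)--(c) it differs from $1-mz+\binom m2z^2$ by at most $\frac32b+\tau/K$. The real part of that quadratic is $1-ay+b(2y^2-1)$, where $y=\cos\arg z$. As $4b\le a$, this is least at $y=1$. Therefore
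\[
|D|\ge1-a+b-\tfrac32b-\tau/K\ge\tfrac34-\tfrac1{64}-0.0332>0.7 .
\]
In particular $Z(\cH)\ne0$. The estimate holds whichever axis was fixed.

Now take any subspace $s$ of codimension $k\ge1$, and choose an axis to which it is not parallel. Then $R(s)=N(s)/D$, and by (a),
\[
|N(s)|\le K^{k-1}(1+K|z|)^m\le K^{k-1}\exp(0.8)<0.7K^k .
\]
This proves \eqref{E:all}.

Finally let $k=1$. If $s\in\cH$, then $R(s)=0$. Otherwise the terms with $I=\eset$ cancel in $N(s)-D$, and the terms with $|I|=1$, $|I|=2$, and $|I|\ge3$ give
\[
|N(s)-D|\le\tfrac32a+(K^2+K)b+(\tau+\tau/K)\le0.375+0.42+0.14<\tfrac32|D| .
\]
This proves \eqref{E:hyp}.
\end{proof}

\section{In which graphs change their coordinates}\label{graphs}

\subsection*{Unsigned graphs}
In the usual coordinates $\cH[\G]$ has width at most $\Delta$. Better coordinates come from a theorem of Gomory and Hu \cite{GH}. Given a graph with nonnegative edge capacities, there is a tree on the same nodes, not necessarily a subgraph, such that deleting any tree edge $ij$ splits the nodes into the two sides of a minimum $ij$-cut of the graph.

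\begin{cor}\label{C:mmf}
If $\G$ has at least one edge, every chromatic root of $\G$ has modulus less than $4\Lambda(\G)$.
\end{cor}

\begin{proof}
Take a Gomory--Hu tree for unit capacities and choose a root. For each node $i$ let $b_i$ be the indicator vector of the set consisting of $i$ and its descendants. These vectors form a triangular basis of $\bbR^n$. The hyperplane of an edge fails to be parallel to $b_i$ exactly when the edge has one end in that set. For the root there is no such edge. For any other node these edges form a minimum cut between two nodes, so by Menger's theorem there are at most $\Lambda(\G)$ of them. Apply Theorem \ref{T:width}.
\end{proof}

In the new coordinates the equation of an edge has one variable for each edge of a path in the tree. It is therefore essential that Theorem \ref{T:width} ignores the length of the equations.

\begin{prob}
The complete graph $K_{\Lambda+1}$ has maxmaxflow $\Lambda$ and the root $\Lambda$, so the order of the bound is correct. We do not expect $4$ to be the best constant. What is?
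\end{prob}

\subsection*{Matroids and flows}
The case $\bbF=\bbF_2$ of the next result is the conjecture on binary matroids.

\begin{cor}\label{C:matroid}
Let $M$ be a loopless matroid represented over a field by a matrix with at most $\Lambda$ nonzero entries in each row, where $\Lambda\ge1$. Then every root of $p_M$ has modulus less than $4\Lambda$. In particular, if the cycle space of a bridgeless graph is spanned by cycles of length at most $\Lambda$, then every root of its flow polynomial has modulus less than $4\Lambda$.
\end{cor}

\begin{proof}
Read the columns as linear forms, with one variable for each row. Their kernels form an arrangement $\cH$ of width at most $\Lambda$, and $p_\cH$ is $p_M$ times a power of $q$. For the second statement take the incidence vectors of the cycles, over $\bbF_2$, as the rows. This matrix represents the cographic matroid, whose characteristic polynomial is the flow polynomial.
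\end{proof}

\subsection*{Signed graphs}
A signed graph $\Sigma$ has a chromatic polynomial $\chi_\Sigma$ and a zero-free chromatic polynomial $\chi^*_\Sigma$ \cite{SGC}. After a shift of the variable they are the two constituents of one inside-out Ehrhart quasipolynomial \cite[Section 5]{BZ}. We can bound the roots of both. Here we allow negative loops and halfedges; a \emph{link} is an edge with two distinct ends.

\begin{cor}
Let $\Sigma$ be a signed graph with at least one link and no positive loops or loose edges. Suppose that at most $\Delta$ edges meet any node and that the links form a graph of maxmaxflow $\Lambda$. Then the roots of $\chi_\Sigma$ have modulus less than $4\Delta$, and those of $\chi^*_\Sigma$ have modulus less than $4\Lambda$.
\end{cor}

\begin{proof}
By \cite[Section 5]{BZ}, $\chi_\Sigma$ is the characteristic polynomial of an arrangement with one equation for each edge, involving only the variables at its ends. That arrangement has width at most $\Delta$.

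By \cite[Theorem 2.4]{SGC}, $\chi^*_\Sigma(q)=\sum(-1)^{|S|}q^{k(S)}$, where $S$ runs over the balanced edge sets and $k(S)$ counts the components of the spanning subgraph. Assign to a link $ij$ the hyperplane $x_i+x_j=0$ of $\bbF_2^n$ if it is positive and $x_i+x_j=1$ if it is negative. A set $S$ of links is balanced exactly when its hyperplanes meet, and the intersection then has dimension $k(S)$. Thus $\chi^*_\Sigma$ is the characteristic polynomial of this affine arrangement. The basis in the proof of Corollary \ref{C:mmf} shows that its width is at most $\Lambda$.
\end{proof}

\section{In which connected sets replace coordinates}\label{matroids}

We now give up the linear bound in exchange for a purely combinatorial hypothesis.

\begin{thm}\label{T:connected}
Let $M$ be a loopless matroid and $\lambda\ge1$. Suppose that, for every element $e$,
\begin{equation}\label{E:connected}
\sum_{X\ni e,\ X\text{ connected}}\lambda^{-|X|}\le1 .
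\end{equation}
Put $d:=4\lambda^2$ and $K:=(8\lambda)^{2d+1}$. Then every root of $p_M$ has modulus less than $(4K\lambda)^{2d}$.
\end{thm}

We need to know that such a matroid is sparse.

\begin{lem}\label{L:sparse}
Let $\gamma\ge1$. Suppose that, for each element of a loopless matroid, the circuits $C$ through it satisfy $\sum_C\gamma^{-|C|}\le1$. Then $|X|\le4\gamma^2r(X)$ for every set $X$.
\end{lem}

\begin{proof}
Keep each element of $X$ independently with probability $x:=1/(2\gamma^2)$. Given that $e$ is kept, the probability that it lies in a kept circuit is at most $\sum_{C\ni e}x^{|C|-1}$. This is at most $\frac12\sum_{C\ni e}\gamma^{-|C|}\le\frac12$, because $|C|\ge2$. So the expected number of coloops of the kept set is at least $x|X|/2$. There are never more than $r(X)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:connected}]
Circuits are connected, so $|X|\le d\,r(X)$ for all $X$. Let $|z|\le(4K\lambda)^{-2d}$. We prove by induction on $|W|$ that
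\begin{align}
|Z(W\setm e)|&\le2|Z(W)|&&\text{for } e\in W,\label{E:delete}\\
|Z_A(W)|&\le K^{|A|}|Z(W)|&&\text{for } A\subseteq E\setm W.\label{E:contract}
\end{align}
As $Z(\eset)=1$, the first inequality implies $Z(E)\neq0$. Both are trivial for $W=\eset$. For larger $W$, \eqref{E:delete} follows from the identity $Z(W)=Z(W\setm e)-zZ_{\{e\}}(W\setm e)$, the induction hypothesis, and $K|z|\le\frac12$.

To prove \eqref{E:contract} we first remove the part of $W$ that is dense in $M/A$. Let $T\subseteq W$ be maximal subject to $|T|\ge2d\,r_A(T)$, and put $W':=W\setm T$. Then $|T|\le d\,r(A\cup T)\le d|A|+|T|/2$, so $|T|\le2d|A|$. We have
\begin{equation}\label{E:dense}
Z_A(W)=\sum_{T'\subseteq T}(-1)^{|T'|}z^{r_A(T')}Z_{A\cup T'}(W').
\end{equation}
Fix $B=A\cup T'$. By submodularity and the maximality of $T$,
\begin{equation}\label{E:rank}
r_B(J)\ge r_{A\cup T}(J)\ge|J|/(2d)\qquad\text{for all }J\subseteq W'.
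\end{equation}

By M\"obius inversion, $z^{r_B(U)-r(U)}=\sum_{J\subseteq U}c_J$ for $U\subseteq W'$, where
\[
c_J:=\sum_{U\subseteq J}(-1)^{|J\setm U|}z^{r_B(U)-r(U)}.
\]
Substituting this in the definition of $Z_B(W')$ gives
\begin{equation}\label{E:MM}
Z_B(W')=\sum_{J\subseteq W'}(-1)^{|J|}c_J\,z^{r(J)}Z_J(W'\setm J).
\end{equation}
The exponent $r_B(U)-r(U)$ does not increase as $U$ grows, and $|z|\le1$. Together with \eqref{E:rank} this shows that
\[
|c_Jz^{r(J)}|\le2^{|J|}|z|^{r_B(J)}\le(2K\lambda)^{-|J|}.
\]
Also $|Z_J(W'\setm J)|\le K^{|J|}|Z(W'\setm J)|$, trivially for $J=\eset$ and by induction otherwise. By \eqref{E:delete}, $|Z(W'\setm J)|\le2^{|J|+|T|}|Z(W)|$. So the term of $J$ in \eqref{E:MM} has modulus at most $2^{|T|}\lambda^{-|J|}|Z(W)|$.

Suppose a component of the restriction to $B\cup J$ misses $B$. Adding one of its elements to $U\subseteq J$ does not change $r_B(U)-r(U)$, so $c_J=0$. For every other $J$, the set $B\cup J$ is a disjoint union of connected sets, each containing an element of $B$. By \eqref{E:connected}, the sum of $\lambda^{-|B|-|J|}$ over these $J$ is at most $\prod_{e\in B}(1+1)$. Therefore
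\[
|Z_B(W')|\le2^{|T|}(2\lambda)^{|B|}|Z(W)|.
\]
Now \eqref{E:dense} yields $|Z_A(W)|\le4^{|T|}(2\lambda)^{|A|+|T|}|Z(W)|\le K^{|A|}|Z(W)|$.
\end{proof}

\section{In which cycles decide the matter}\label{cycles}

For graphs, Theorem \ref{T:connected} has a converse, and it is enough to count cycles. All graphs in this section are simple.

\begin{thm}\label{T:cycles}
For a class of simple graphs closed under taking subgraphs, the following are equivalent.
\begin{enumerate}[\rm(i)]
\item The chromatic roots of the graphs in the class form a bounded set.
\item There is a constant $c$ such that, for all $k$, each edge of each graph in the class lies on at most $c^k$ cycles of length $k$.
\item There is a constant $c$ such that, for all $m$, each edge of each graph in the class lies in at most $c^m$ blocks with $m$ edges.
\end{enumerate}
\end{thm}

Clearly (iii) implies (ii). It implies (i) by Theorem \ref{T:connected} with $\lambda=2c$. Two implications remain. The first uses the classical principle, due to Mayer, that the logarithm of a partition function is a sum over blocks.

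\begin{proof}[Proof that {\rm(i)} implies {\rm(iii)}]
Let $\rho\ge1$ bound the moduli of the roots, and let $\G$ be a graph in the class with $n$ nodes. For an edge set $B$ we have $Z(B)=\prod_i(1-q_iz)$, where the $q_i$ are the $r(B)$ nonzero chromatic roots of the subgraph $B$. The coefficient of $z$ shows that $|B|\le\rho\,r(B)$. Regarding $\log Z(B)$ as a power series in $z$, we also have
\begin{equation}\label{E:log}
\big|[z^k]\log Z(B)\big|\le n\rho^k .
\end{equation}

Define $\varphi(A):=\sum_{B\subseteq A}(-1)^{|A\setm B|}\log Z(B)$, so that $\log Z(B)=\sum_{A\subseteq B}\varphi(A)$. Since $\log Z$ is additive over direct sums, $\varphi(A)=0$ unless $A$ is a block. Expanding the logarithm gives
\[
\varphi(A)=\sum_{j\ge1}\frac{(-1)^{j-1}}{j}\sum_{\substack{U_1,\dots,U_j\ne\eset\\U_1\cup\dots\cup U_j=A}}\ \prod_{i=1}^j(-1)^{|U_i|}z^{r(U_i)} .
\]
If $A$ is a block and $j\ge2$, then $\sum_ir(U_i)>r(A)$, for equality would make $A$ the direct sum of the $U_i$. Hence
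\[
\varphi(A)=(-1)^{|A|}z^{r(A)}+O(z^{r(A)+1}).
\]

Keep each node with probability $x$ and each edge with probability $y$, independently, and let $B$ consist of the kept edges whose ends are both kept. A block $A$ has $r(A)+1$ nodes, so the expectation of $[z^k]\log Z(B)$ is
\[
\Phi(x,y)=\sum_{\text{blocks }A:\ r(A)\le k}x^{r(A)+1}y^{|A|}\,[z^k]\varphi(A).
\]
This polynomial has degree at most $k+1$ in $x$ and at most $\rho k$ in $y$. Its coefficient of $x^{k+1}y^m$ is $(-1)^m$ times the number of blocks of rank $k$ with $m$ edges. By \eqref{E:log}, $|\Phi|\le n\rho^k$ on the unit square.

By Bernstein's inequality for ellipses, a polynomial of degree at most $j$ that is bounded by $1$ on $[0,1]$ is bounded by $(3+\sqrt8)^j\le6^j$ on the unit circle. By Cauchy's estimate, so are its coefficients. Applying this in each variable, we find that the coefficients of $\Phi$ have modulus at most $n\rho^k6^{(\rho+2)k}$. The rank of a block is at most its size. So there is a constant $C$, depending only on $\rho$, such that a graph in the class with $n$ nodes has at most $nC^m$ blocks with at most $m$ edges.

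Now suppose an edge $e$ lies in $N\ge1$ blocks with $m$ edges. Their union is a graph in the class with at most $2mN$ nodes. Any two of them share $e$, so their union is a block with at most $2m$ edges, and each such block comes from at most $3^{2m}$ ordered pairs. Thus $N^2\le9^m\cdot2mN\cdot C^{2m}$, and $N\le(18C^2)^m$.
\end{proof}

For the last implication we need two lemmas. Fix a graph $\G$ that satisfies (ii) with $c\ge1$, and put $\gamma:=2c$. Then the cycles $C$ through any edge satisfy
\begin{equation}\label{E:cycles}
\sum_C\gamma^{-|C|}\le1 .
\end{equation}
Put $t:=\gamma^{-3}$, $\beta:=16\gamma^3$, and $\omega:=\beta^3$. A nonempty node set $S$ is \emph{connected} if it induces a connected subgraph. An \emph{ear} of $S$ is a path, possibly a single edge, with two distinct ends in $S$ and no other node in $S$. Let
\[
f(S):=\sum_I t^{|I|},
\]
summed over the edge sets $I$ of forests that contain no ear of $S$, and let $f_0$ be the same sum over all forests. Enlarging $S$ cannot increase $f(S)$.

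\begin{lem}\label{L:forest}
If $S$ is connected, then $f(S)\ge\beta^{-|S|}f_0$.
\end{lem}

\begin{proof}
Let $A$ be the edge set of a tree in $\G$ with node set $S$. Split any forest $I$ into three parts: $I\cap A$; the set $J$ of edges of $I\setm A$ that lie on cycles of $A\cup I$; and the rest. The rest contains no ear of $S$, since an ear disjoint from $A$ closes a cycle with $A$. Hence $f_0\le2^{|A|}f(S)\sum_Jt^{|J|}$, where $J$ runs over the sets that can occur.

By Jaeger's $8$-flow theorem \cite{Jaeger}, the edge set of a bridgeless graph is a union of three sets, each of which is an edge-disjoint union of cycles. Apply this to the union of the cycles of $A\cup J$, obtaining $Q_1,Q_2,Q_3$. Then
\[
J=(Q_1\cup Q_2\cup Q_3)\setm A,\qquad |Q_1|+|Q_2|+|Q_3|\le3(|A|+|J|).
\]
Because $J$ is a forest, every cycle in $Q_i$ contains an edge of $A$. By \eqref{E:cycles}, the sum of $\gamma^{-|Q|}$ over all edge-disjoint unions $Q$ of such cycles is at most $2^{|A|}$. So $\sum_Jt^{|A|+|J|}\le8^{|A|}$, and $f_0\le\beta^{|A|}f(S)$.
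\end{proof}

Put $\psi(S):=\beta^{2|S|}f(S)$. The \emph{hull} of a connected set is a connected superset on which $\psi$ is least, ties being broken by a fixed rule. A hull $S$ is \emph{stable}, meaning that $\psi(S')\ge\psi(S)$ for every connected $S'\supseteq S$. An arbitrary connected set may have quadratically many short ears. The next lemma shows that a stable one cannot.

\begin{lem}\label{L:ears}
Let $S$ be stable.
\begin{enumerate}[\rm(a)]
\item From a node outside $S$ there are at most $\omega^k$ paths of length $k$ that meet $S$ exactly in their last node.
\item At most $L^k|S|$ edges lie on ears of $S$ of length at most $k$, where $L\ge1$ depends only on $\gamma$.
\end{enumerate}
\end{lem}

\begin{proof}
(a) Let $P$ be such a path. A forest counted by $f(S\cup V(P))$ has at most one node of $S\cup V(P)$ in each component. It is therefore edge-disjoint from $P$, and adding $P$ to it gives a forest counted by $f(S)$. The resulting forest contains no other such path from the given node. Hence $\sum_Pt^kf(S\cup V(P))\le f(S)$. By stability each term is at least $t^k\beta^{-2k}f(S)\ge\omega^{-k}f(S)$.

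(b) Suppose there are $N_k$ ears of length $k$. By (a), a node outside $S$ lies on at most $k\omega^k$ of them. So we can greedily choose at least $N_k/(k^2\omega^k)$ of them that are internally disjoint. Regard these as the edges of a loopless multigraph on $S$. A cycle of length $j$ in the multigraph is a cycle of length $jk$ in $\G$, so Lemma \ref{L:sparse} applies with $\gamma^k$ in place of $\gamma$. It gives $N_k\le4k^2(\omega\gamma^2)^k|S|$. The number of edges in question is at most $\sum_{j\le k}jN_j$.
\end{proof}

\begin{proof}[Proof that {\rm(ii)} implies {\rm(iii)}]
Fix a linear order on the edges of $\G$. Let $H$ be a block with $n\ge3$ nodes that contains a given edge $e$. We enclose $H$ in a set of at most $2n$ nodes and show that this set has a short description.

\emph{Enclosing the block.}
Let $S_0$ be the hull of the two ends of $e$. If $V(H)\not\subseteq S_i$, let $e_i$ be the first edge of $H$ with exactly one end in $S_i$. As $H$ is $2$-connected and has at least two nodes in $S_i$, it contains an ear $P_i$ of $S_i$ that begins with $e_i$. Let $k_i\ge2$ be its length, and let $S_{i+1}$ be the hull of $S_i\cup V(P_i)$. The process ends with a stable set $S\supseteq V(H)$.

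The interiors of the $P_i$ are disjoint, so $\sum(k_i-1)\le n-2$ and $\sum k_i\le2n$. We have $\psi(S_0)\le\beta^4f_0$ and $\psi(S_{i+1})\le\beta^{2(k_i-1)}\psi(S_i)$. Thus $\psi(S)\le\beta^{2n}f_0$. Lemma \ref{L:forest} gives $\psi(S)\ge\beta^{|S|}f_0$, so $|S|\le2n$.

\emph{Describing the set.}
For each $k$ keep a list of edges. At stage $i$ append to list $k$, in order, the edges not already on it that lie on an ear of $S_i$ of length at most $k$. An ear of $S_i$ breaks up into ears of $S$. So, by Lemma \ref{L:ears}(b), list $k$ never has more than $2nL^k$ entries.

For each $i$ record a triple $(k_i,a_i,b_i)$. Here $a_i\le2nL^{k_i}$ is the position of $e_i$ in list $k_i$. The number $b_i$ is the lexicographic position of $P_i$ among the ears of $S_i$ of length $k_i$ that begin with $e_i$; by Lemma \ref{L:ears}(a), $b_i\le\omega^{k_i}$.

We claim that the \emph{unordered} set of triples determines $S$. Suppose $S_0,\dots,S_i$ have been recovered. Then we know the lists up to stage $i$. Consider the triples that point to a position already filled by an edge with exactly one end in $S_i$. These edges are distinct and all belong to $H$. If the process has ended, there are none. If it has not, $e_i$ is among them, and by its definition it is the first of them. Its triple determines $P_i$ and hence $S_{i+1}$. This proves the claim.

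\emph{Counting.}
There are at most $2n(L\omega)^k$ possible triples with first entry $k$. Put $y:=1/(2L\omega)$. The number of sets of triples whose first entries sum to at most $2n$ is at most
\[
y^{-2n}\prod_{k\ge1}(1+y^k)^{2n(L\omega)^k}\le(2L\omega)^{2n}\exp(2n).
\]
By Lemma \ref{L:sparse}, $S$ spans at most $8\gamma^2n$ edges, and $H$ is a subset of them. So the number of choices for $H$ is at most $C^n$, where $C$ depends only on $\gamma$. A block with $m\ge3$ edges has at most $m$ nodes, and (iii) follows.
\end{proof}

The criterion is easy to apply.

\begin{cor}\label{C:vertex}
The chromatic roots of a simple graph are bounded in terms of the greatest number of internally disjoint paths joining two of its nodes. A class of simple graphs closed under topological minors, and in particular a minor-closed class, has bounded chromatic roots if and only if it omits some $K_{2,t}$.
\end{cor}

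\begin{proof}
Consider the graphs in which no two nodes are joined by more than $\kappa$ internally disjoint paths. They form a subgraph-closed class. In such a graph let $N_k$ be the largest number of paths of length $k$ between two nodes. By Menger's theorem there is a set of at most $\kappa$ nodes that meets the interior of every path of length at least $2$ between two given nodes. So $N_1\le1$, and $N_k\le\kappa\sum_{0<i<k}N_iN_{k-i}$ for $k\ge2$. Comparison with the Catalan recurrence gives $N_k\le(4\kappa)^{k-1}$, and (ii) holds.

A class closed under topological minors that omits $K_{2,t}$ satisfies this hypothesis with $\kappa=t$. A class containing every $K_{2,t}$ violates (ii) at $k=4$.
\end{proof}

\begin{exam}
Begin with one edge. In each round erect a triangle, with a new node, on every edge created in the previous round. After $j$ rounds the ends of the first edge are joined by $j+1$ edge-disjoint paths. Yet the graph is outerplanar, so no two nodes are joined by four internally disjoint paths. Thus the hypothesis of Corollary \ref{C:vertex} is strictly weaker than bounded maxmaxflow.
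\end{exam}

\begin{prob}
The bounds in this section are effective but very large. Is the bound in Corollary \ref{C:vertex} in fact linear? Does Theorem \ref{T:cycles} hold for simple matroids, with circuits in place of cycles?
\end{prob}

\section{In which we admit subspaces and weights}\label{subspace}

At a small cost in the constant, Theorem \ref{T:width} extends to weighted arrangements and to the subspace arrangements of \cite[Section 8]{BZ}.

\begin{thm}\label{T:weights}
Let $\cH$ be a weighted arrangement of width at most $\Lambda>0$. Suppose that all members are hyperplanes, or that $\Lambda\ge1$. Then $Z(\cH)\ne0$ whenever $|q|\ge4.32\Lambda$.
\end{thm}

\begin{proof}
Let $K:=3.3$, so that $\exp(K\Lambda|z|)<2.15$. We prove by induction on $n$ that $Z(\cH)\neq0$ and $|Z(s,\cH)|\le K^{\codim s}|Z(\cH)|$ for every subspace $s$. Either hypothesis ensures that $(K|z|)^{c_I}\le(K|z|)^{|I|}$ in Lemma \ref{L:project}. Moreover,
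\[
\sum_{I\subseteq\cT}|v^I|(K|z|)^{|I|}\le\exp(K\Lambda|z|)<2.15 .
\]
For $s=\bbF^n$ the term $I=\eset$ of \eqref{E:project} equals $Z(\cH')$. So, for any axis,
\[
|Z(\cH)|\ge\Big(1-\frac{1.15}{K}\Big)|Z(\cH')|=\frac{2.15}{K}\,|Z(\cH')| .
\]
If $s$ has codimension $k\ge1$, choose an axis to which it is not parallel. Then $|Z(s,\cH)|\le2.15K^{k-1}|Z(\cH')|\le K^k|Z(\cH)|$.
\end{proof}

\begin{exam}[The Potts model]
Give the edges of $\G$ complex weights with $|1+v_e|\le1$, not all zero. Let $\Lambda$ be the largest value of a maximum flow between two nodes for the capacities $|v_e|$. A Gomory--Hu tree shows that the weighted arrangement of $\G$ has width at most $\Lambda$. Hence the partition function $\sum_Aq^{k(A)}\prod_{e\in A}v_e$, where $k(A)$ counts the components of the spanning subgraph $A$, has no zero with $|q|\ge4.32\Lambda$. Sokal \cite{Sokal} proved this with the weighted maximum degree in place of $\Lambda$ and a larger constant.
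\end{exam}

\begin{exam}[Hypergraphs]
Consider a hypergraph of maximum degree $\Delta\ge1$ whose edges have at least two nodes. Each edge forbids the subspace on which its coordinates are all equal. This arrangement has width at most $\Delta$, and its characteristic polynomial is the chromatic polynomial of the hypergraph. So the chromatic roots have modulus less than $4.32\Delta$, whatever the sizes of the edges. Fadnavis \cite{Fad} obtained a bound for uniform hypergraphs that depends on the edge size.
\end{exam}

\begin{thebibliography}{99}

\bibitem{BZ} M.~Beck and T.~Zaslavsky, Inside-out polytopes. \emph{Adv. Math.} 205 (2006), 134--162.

\bibitem{BR} F.~Bencs and G.~Regts, Improved bounds on the zeros of the chromatic polynomial of graphs and claw-free graphs. Preprint, 2025.

\bibitem{BDS} N.~L. Biggs, R.~M. Damerell, and D.~A. Sands, Recursive families of graphs. \emph{J. Combin. Theory Ser. B} 12 (1972), 123--131.

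\bibitem{Dob} R.~L. Dobrushin, Estimates of semi-invariants for the Ising model at low temperatures. \emph{Amer. Math. Soc. Transl. Ser. 2} 177 (1996), 59--81.

\bibitem{Fad} S.~Fadnavis, On the roots of hypergraph chromatic polynomials. Preprint, 2015.

\bibitem{FP} R.~Fern\'andez and A.~Procacci, Regions without complex zeros for chromatic polynomials on graphs with bounded degree. \emph{Combin. Probab. Comput.} 17 (2008), 225--238.

\bibitem{GH} R.~E. Gomory and T.~C. Hu, Multi-terminal network flows. \emph{J. Soc. Indust. Appl. Math.} 9 (1961), 551--570.

\bibitem{Jackson} B.~Jackson, Zeros of chromatic and flow polynomials of graphs. \emph{J. Geom.} 76 (2003), 95--109.

\bibitem{JS} B.~Jackson and A.~D. Sokal, Maxmaxflow and counting subgraphs. \emph{Electron. J. Combin.} 17 (2010), R99.

\bibitem{Jaeger} F.~Jaeger, Flows and generalized coloring theorems in graphs. \emph{J. Combin. Theory Ser. B} 26 (1979), 205--216.

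\bibitem{JPR} M.~Jenssen, V.~Patel, and G.~Regts, Improved bounds for the zeros of the chromatic polynomial via Whitney's broken circuit theorem. \emph{J. Combin. Theory Ser. B} 169 (2024), 233--252.

\bibitem{MM} J.~E. Mayer and E.~Montroll, Molecular distribution. \emph{J. Chem. Phys.} 9 (1941), 2--16.

\bibitem{Oxley} J.~Oxley, \emph{Matroid Theory}, 2nd ed. Oxford University Press, 2011.

\bibitem{Penrose} O.~Penrose, Convergence of fugacity expansions for classical systems. In \emph{Statistical Mechanics: Foundations and Applications}, Benjamin, 1967, 101--109.

\bibitem{RS} G.~F. Royle and A.~D. Sokal, Linear bound in terms of maxmaxflow for the chromatic roots of series-parallel graphs. \emph{SIAM J. Discrete Math.} 29 (2015), 2117--2159.

\bibitem{ST} R.~Shrock and S.-H. Tsai, Ground-state degeneracy of Potts antiferromagnets: cases with noncompact $W$ boundaries having multiple points at $1/q=0$. \emph{J. Phys. A} 31 (1998), 9641--9665.

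\bibitem{Sokal} A.~D. Sokal, Bounds on the complex zeros of (di)chromatic polynomials and Potts-model partition functions. \emph{Combin. Probab. Comput.} 10 (2001), 21--77.

\bibitem{Dense} A.~D. Sokal, Chromatic roots are dense in the whole complex plane. \emph{Combin. Probab. Comput.} 13 (2004), 221--261.

\bibitem{Whitney} H.~Whitney, A logical expansion in mathematics. \emph{Bull. Amer. Math. Soc.} 38 (1932), 572--579.

\bibitem{SGC} T.~Zaslavsky, Signed graph coloring. \emph{Discrete Math.} 39 (1982), 215--228.

\end{thebibliography}

\end{document}
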